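\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Leb}{\mathcal{L}^n}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\Ds}{D_{\mathrm{sym}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title[Lorentz embeddings for energies of linear growth]{Optimal Lorentz embeddings for energies of linear growth via Gehring's lemma}
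\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Sobolev inequality for vector fields
\[
\norm{u}_{L^{\frac{n}{n-1}}(\Omega)}\le C\int_\Omega F(x,u,Du)
\]
implies the same inequality with the Lorentz space $L^{\frac{n}{n-1},1}(\Omega)$ as target. The integrand $F$ is any Borel function of linear growth, and the new constant grows with the optimal power of the old one. A higher-order version covers linear operators with bounded measurable coefficients. We then determine all the continuous positively homogeneous integrands, of any order and without assumption of convexity or sign, for which the Lorentz estimate holds on $\R^n$. The main step is a reverse H\"older inequality for almost extremal fields.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $n\ge2$, let $V\ne\{0\}$ be a finite-dimensional Euclidean space, and set, once and for all,
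\[
p=\frac{n}{n-1}.
\]
The inequality $\norm{u}_{L^p}\le C\norm{Du}_{L^1}$ of Gagliardo \cite{Gagliardo} and Nirenberg \cite{Nirenberg} was sharpened by Alvino \cite{Alvino} to
\begin{equation}\label{eq:Alvino}
\norm{u}_{L^{p,1}(\R^n)}\le C\norm{Du}_{L^1(\R^n)},\qquad u\in C_c^\infty(\R^n,V).
\end{equation}
The two estimates are in fact equivalent: by Maz'ya's truncation method \cite{MazyaBook}, one gets \eqref{eq:Alvino} by applying the Lebesgue estimate to the truncations of $\abs u$ between consecutive powers of $2$.

This method breaks down when only part of the derivative is controlled. The basic example is the Korn--Sobolev inequality of Strauss \cite{Strauss}, in which $Du$ is replaced by its symmetric part $\Ds u$. The symmetric derivative of a truncation of $u$ involves the whole of $Du$, which is not controlled in $L^1$ \cite{Ornstein}. Following work of Bourgain and Brezis \cite{BB}, Van Schaftingen \cite[Theorem 1.3]{VS} proved that a homogeneous operator $A(D)$ of order $k$ with constant coefficients satisfies
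\begin{equation}\label{eq:VS}
\norm{D^{k-1}u}_{L^p(\R^n)}\le C\norm{A(D)u}_{L^1(\R^n)}
\end{equation}
exactly when it is elliptic and canceling, and he asked whether $L^p$ could be replaced by $L^{p,1}$.

Spector and Van Schaftingen \cite{SVS} obtained this improvement for first-order elliptic and $(n-1)$--canceling operators, which include $\Ds$. They deduced that for first-order operators in the plane the Lebesgue and Lorentz estimates are equivalent. The div--curl and Hodge systems were treated by Hern\'andez, Rai\c{t}\u{a} and Spector \cite{HS,HRS}. Stolyarov \cite{Stolyarov} settled the question for all elliptic and canceling operators, as part of a theorem on translation and dilation invariant spaces of distributions that also gives Besov estimates. Later developments concern rearrangement-invariant norms \cite{BCS}, anisotropic dilations \cite{StolyarovAniso} and the Hodge system on smooth compact manifolds \cite{GHS}. All these arguments use the linearity of the operator together with constant or smooth coefficients.

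\medbreak

Our main result is that the equivalence found in the plane in \cite{SVS} requires no structure. It holds in every dimension, on every open set, and for every first-order energy of linear growth.

\begin{theorem}\label{thm:first}
Let $\Omega\subseteq\R^n$ be open, and let $\U$ be a linear subspace of $C_c^\infty(\R^n,V)$ that is stable under multiplication by functions of $C_c^\infty(\R^n)$. Let $F:\Omega\times V\times\operatorname{Lin}(\R^n,V)\to\R$ be a Borel function such that
\begin{equation}\label{eq:growth}
\abs{F(x,v,M)}\le L\abs M+b(x)\abs v
\end{equation}
for some $L>0$ and $b\in L^1_{\mathrm{loc}}(\R^n)$. Assume that, for some $q\in[p,\infty)$ and $S>0$,
\[
\norm{u}_{L^{p,q}(\Omega)}\le S\int_\Omega F(x,u,Du)\dif x\qquad\text{for every }u\in\U.
\]
Then, with a constant $C$ depending only on $n$ and $q$,
\[
\norm{u}_{L^{p,1}(\Omega)}\le C\,S\,(1+SL)^{q-1}\int_\Omega F(x,u,Du)\dif x\qquad\text{for every }u\in\U.
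\]
\end{theorem}

The case $q=p$ is the passage from the Lebesgue to the Lorentz estimate; it also covers a hypothesis with $q<p$, since the Lorentz spaces are nested. The integrand need not be continuous, convex, homogeneous or nonnegative. The class $\U$ may encode Dirichlet, free, tangential or normal boundary conditions. The theorem is false for $q=\infty$, and the exponent $q-1$ cannot be lowered (Proposition~\ref{prop:sharp}).

For derivatives of higher order we need one structural assumption. Let $\T_k$ be the space of symmetric $k$--linear maps from $\R^n$ to $V$, in which $D^ku$ takes its values.

\begin{theorem}\label{thm:higher}
Let $k\ge1$, let $\Omega\subseteq\R^n$ be open and convex, and let $F:\Omega\times\T_k\to\R$ be a Borel function such that $F(x,0)=0$ and, for some $L>0$,
\begin{equation}\label{eq:star}
F(x,tM+N)\le tF(x,M)+L\abs N\qquad\text{for }x\in\Omega,\ t\in[0,1],\ M,N\in\T_k.
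\end{equation}
Assume that, for some $q\in[p,\infty)$ and $S>0$,
\[
\norm{D^{k-1}u}_{L^{p,q}(\Omega)}\le S\int_\Omega F(x,D^ku)\dif x\qquad\text{for every }u\in C_c^\infty(\Omega,V).
\]
Then, with a constant $C$ depending only on $n$, $k$, $q$ and $\dim V$, the same fields satisfy
\[
\norm{D^{k-1}u}_{L^{p,1}(\Omega)}\le C\,S\,(1+SL)^{q-1}\int_\Omega F(x,D^ku)\dif x .
\]
\end{theorem}

Condition \eqref{eq:star} holds when $F(x,\cdot)$ vanishes at $0$, is $L$--Lipschitz, and is either convex or positively homogeneous of degree one. In particular, Theorem~\ref{thm:higher} derives Stolyarov's Lorentz estimate for differential operators directly from \eqref{eq:VS}. It applies equally to operators with bounded measurable coefficients (Theorem~\ref{thm:variable}).

\medbreak

It remains to decide which energies satisfy a Sobolev inequality. For homogeneous integrands that do not depend on $x$ we give a complete answer. By a \emph{critical singularity} we mean a map $w\in C^\infty(\R^n\setminus\{0\},V)$ such that $D^{k-1}w$ is positively homogeneous of degree $1-n$ and is not identically zero.

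\begin{definition}\label{def:EC}
Let $F:\T_k\to\R$ be continuous and positively homogeneous of degree one. We call $F$ \emph{elliptic} if, for all $v\in V\setminus\{0\}$ and $\xi\in\R^n\setminus\{0\}$, there are linear forms $\ell_1\le F$ and $\ell_2\le F$ on $\T_k$ such that
\[
\ell_1(v\otimes\xi^{\otimes k})\ne\ell_2(v\otimes\xi^{\otimes k}).
\]
We call $F$ \emph{canceling} if $\int_{\Sph}F(D^kw)\dif\mathcal H^{n-1}>0$ for every critical singularity $w$.
\end{definition}

\begin{theorem}\label{thm:char}
Let $k\ge1$, let $F:\T_k\to\R$ be continuous and positively homogeneous of degree one, and let $1\le q<\infty$. The estimate
\begin{equation}\label{eq:char}
\norm{D^{k-1}u}_{L^{p,q}(\R^n)}\le C\int_{\R^n}F(D^ku),\qquad u\in C_c^\infty(\R^n,V),
\end{equation}
holds for some $C>0$ if and only if $F$ is elliptic and canceling. For $q=\infty$, it holds if and only if $F$ is elliptic.
\end{theorem}

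The linear theory is the case $F(D^ku)=\abs{A(D)u}$. Here are two nonlinear instances. In the plane, with $u^\perp=(-u_2,u_1)$, the Korn--Sobolev inequality of \cite[Theorem 1]{SVS} improves to
\begin{equation}\label{eq:ex1}
\norm{u}_{L^{2,1}(\R^2)}\le C\int_{\R^2}\min\bigl\{\abs{\Ds u},\abs{\Ds (u^\perp)}\bigr\}.
\end{equation}
For $n\ge3$ and $u\in C_c^\infty(\R^n)$ one has
\begin{equation}\label{eq:ex2}
\norm{Du}_{L^{p,1}(\R^n)}\le C\int_{\R^n}\bigl(\abs{\Delta u}+\abs{\det D^2u}^{1/n}\bigr).
\end{equation}
Both inequalities become false, even with target $L^p$, if the integrand is replaced by its convex envelope. They therefore do not follow by pointwise comparison with a linear operator. Nonlinear endpoint estimates of other kinds appear in Maz'ya's $\Phi$--inequalities \cite{Mazya}, where the nonlinearity is on the left-hand side, and in the work of Guerra, Rai\c{t}\u{a} and Schrecker on cone-valued fields \cite{GRS}.

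We have not been able to decide whether Theorem~\ref{thm:higher} holds in the generality of Theorem~\ref{thm:first}.

\begin{question}
For $k\ge2$, can \eqref{eq:star} be replaced by the bound $\abs{F(x,M)}\le L\abs M$?
\end{question}

Our proof of Theorems~\ref{thm:first} and~\ref{thm:higher} cuts the field in its domain rather than in its range. It borrows from regularity theory the principle that minimizers satisfy reverse H\"older inequalities \cite{GG}, to which Gehring's lemma \cite{Gehring} applies. A different cutting procedure, on closed curves, is used in \cite{HS}. The necessity of ellipticity in Theorem~\ref{thm:char} rests on the convexity theorem of Kirchheim and Kristensen \cite{KK}.

Section~\ref{sec:prelim} collects facts on Lorentz spaces and coverings. Section~\ref{sec:idea} explains the mechanism for a linear operator, and Section~\ref{sec:lemmas} contains the two lemmas that make it rigorous. We prove Theorems~\ref{thm:first} and~\ref{thm:higher} in Section~\ref{sec:self}, discuss variable coefficients and optimality in Section~\ref{sec:cons}, and prove Theorem~\ref{thm:char}, \eqref{eq:ex1} and \eqref{eq:ex2} in Section~\ref{sec:char}.

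\section{Preliminaries}\label{sec:prelim}

All finite-dimensional spaces carry Euclidean norms $\abs{\,\cdot\,}$. Balls are open, and $\lambda B$ is the ball concentric with $B$ with $\lambda$ times its radius. The constant $C$ may change from line to line. The facts on rearrangements below can be found in \cite[Chapters 2--4]{BS}.

For a measurable function $h$ on $\R^n$, let $h^*$ be the nonincreasing rearrangement of $\abs h$ and let $h^{**}(t)=t^{-1}\int_0^th^*$. For $1\le q<\infty$ the quasinorm of $L^{p,q}(\R^n)$ is given by
\[
\norm h_{p,q}^q=\int_0^\infty\bigl(t^{1/p}h^*(t)\bigr)^q\frac{\dif t}t
=p\int_0^\infty\bigl(\lambda^p\Leb(\{\abs h>\lambda\})\bigr)^{q/p}\frac{\dif\lambda}\lambda ,
\]
and $\norm h_{p,\infty}=\sup_{t>0}t^{1/p}h^*(t)$. When $q\ge p$, the second formula and Minkowski's inequality in $L^{q/p}$ give
\begin{equation}\label{eq:upper}
\norm{h\chi_U}_{p,q}^p\le\sum_i\norm{h\chi_{U_i}}_{p,q}^p\qquad\text{if }U\subseteq\bigcup_iU_i .
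\end{equation}

We call $g:\R^n\to[0,\infty)$ an \emph{admissible weight} if it is measurable and bounded, has bounded support, and satisfies $g^*(t)\le t^{-1/n}$ for all $t>0$. For $h\ge0$, the Hardy--Littlewood inequality and its converse give
\begin{equation}\label{eq:dual}
\int_Ugh\le\int_0^{\Leb(U)}g^*h^*,\qquad
\norm h_{p,1}=\sup_{g\text{ admissible}}\int_{\R^n}gh .
\end{equation}
Hardy's inequality states that, for every $t>0$,
\begin{equation}\label{eq:Hardy}
\int_0^t\bigl(\tau^{1/p}h^{**}(\tau)\bigr)^q\frac{\dif\tau}\tau\le n^q\int_0^t\bigl(\tau^{1/p}h^*(\tau)\bigr)^q\frac{\dif\tau}\tau .
\end{equation}
The uncentered maximal function $\mathcal Mh$ satisfies $(\mathcal Mh)^*\le c_nh^{**}$ \cite[Chapter 3, Theorem 3.8]{BS}, and so
\begin{equation}\label{eq:Herz}
\Leb\bigl(\{\mathcal Mh>c_nh^{**}(t)\}\bigr)\le t .
\end{equation}

We use Whitney's covering lemma in the following form.

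\begin{lemma}\label{lem:Whitney}
There is $N_0=N_0(n)$ such that every open set $U\subset\R^n$ of finite measure is a countable union of balls $B_i$ with the following properties: $2B_i\subseteq U$, $5B_i\not\subseteq U$, and the family $(2B_i)_i$ splits into $N_0$ families of pairwise disjoint balls.
\end{lemma}

\begin{proof}
The function $r(x)=\dist(x,\R^n\setminus U)/4$ is bounded. Vitali's lemma gives points $a_i\in U$ such that the balls $B_i=B(a_i,r_i)$, with $r_i=r(a_i)$, cover $U$ and the balls $\frac15B_i$ are disjoint. If $2B_j$ meets $2B_i$, then $4\abs{r_i-r_j}\le\abs{a_i-a_j}\le2r_i+2r_j$. Hence $r_i/3\le r_j\le3r_i$ and $\frac15B_j\subseteq9B_i$. For given $i$ there are thus at most $135^n$ such indices $j$, and a greedy colouring gives the splitting.
\end{proof}

\section{The idea of the proof in the linear case}\label{sec:idea}

This section is only a guide to the proof and is not used later. Let $J(u)=\int\abs{A[Du]}$, where $A$ is a linear map of norm $L$, and suppose that $\norm u_{L^p}\le J(u)$ for all $u$. By \eqref{eq:dual}, we must bound the best constant $\Lambda$ in
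\[
\int_{\R^n}g\abs u\le\Lambda J(u)
\]
uniformly over admissible weights $g$. Suppose that some $u\ne0$ achieves equality. For a cutoff function $0\le\eta\le1$, the Leibniz rule gives
\[
J(\eta u)+J((1-\eta)u)\le J(u)+2L\int_{\R^n}\abs{D\eta}\abs u .
\]
Since $\Lambda J((1-\eta)u)\ge\int(1-\eta)g\abs u$ and $\Lambda J(u)=\int g\abs u$, it follows that
\[
\norm{\eta u}_{L^p}\le J(\eta u)\le2L\int_{\R^n}\abs{D\eta}\abs u+\frac1\Lambda\int_{\R^n}\eta g\abs u .
\]
The operator no longer appears in the inequality between the extreme terms. Without the last integral, this is a reverse H\"older inequality for $\abs u$ on all balls, and on large balls it forces $u=0$. Gehring's lemma yields integrability above the exponent $p$, which controls the $L^{p,1}$ norm locally and allows the last integral to be absorbed when $\Lambda$ is large. So $\Lambda$ cannot be large.

The actual proof must dispense with the Leibniz rule and with the existence of an extremal.

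\section{A cutting lemma and Gehring's lemma}\label{sec:lemmas}

We treat Theorems~\ref{thm:first} and~\ref{thm:higher} together. In the first case we set $k=1$, and in the second $\U=C_c^\infty(\Omega,V)$, the fields being extended by zero. For $u\in\U$, let $J(u)$ be the integral of $F$ appearing in the statement, and let
\[
h_u=\abs{D^{k-1}u}\,\chi_\Omega .
\]
Condition \eqref{eq:star} and $F(x,0)=0$ imply $\abs{F(x,M)}\le L\abs M$. Thus in both cases $J$ is finite on $\U$ and $J(0)=0$.

\begin{lemma}[Cutting lemma]\label{lem:cut}
Let $u\in\U$, let $B=B(a,r)$, and set $\theta=r^{-1}\int_{3B}h_u$. There is $\varphi\in\U$, supported in $2B$, such that
\begin{enumerate}
\item[(i)] $h_\varphi=h_u$ on $B$,
\item[(ii)] $J(\varphi)+J(u-\varphi)\le J(u)+C_1L\theta$,
\item[(iii)] $\int_{\R^n}gh_\varphi\le\int_{2B}gh_u+C_1\theta$ for every admissible weight $g$.
\end{enumerate}
Here $C_1=5$ in the setting of Theorem~\ref{thm:first}, and $C_1=C_1(n,k,\dim V)$ in that of Theorem~\ref{thm:higher}.
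\end{lemma}

\begin{proof}
If $\theta=0$ we take $\varphi=0$. Assume that $\theta>0$.

\emph{The setting of Theorem~\ref{thm:first}.} Put $s(\rho)=\int_{\partial B(a,\rho)}h_u\dif\mathcal H^{n-1}$. Since $\int_r^{2r}s\le r\theta$, the function $s$ has a Lebesgue point $\rho\in(r,2r)$ with $s(\rho)\le\theta$. For $0<\varepsilon<2r-\rho$, take a smooth function $0\le\eta\le1$ equal to $1$ on $B(a,\rho)$ and to $0$ outside $B(a,\rho+\varepsilon)$, with $\abs{D\eta}\le2/\varepsilon$. The field $\varphi=\eta u$ satisfies (i) and (iii).

Near any point outside the shell $Y_\varepsilon=\{\rho\le\abs{x-a}\le\rho+\varepsilon\}$, one of the fields $\varphi$ and $u-\varphi$ equals $u$ and the other vanishes. As $F(x,0,0)=0$, the bound \eqref{eq:growth} gives
\[
J(\varphi)+J(u-\varphi)-J(u)\le2\int_{Y_\varepsilon\cap\Omega}\bigl(L\abs{Du}+b\abs u\bigr)+\frac{4L}\varepsilon\int_\rho^{\rho+\varepsilon}s .
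\]
The right-hand side tends to $4Ls(\rho)<5L\theta$ as $\varepsilon\to0$, so (ii) holds for small $\varepsilon$.

\emph{The setting of Theorem~\ref{thm:higher}.} If $k\ge2$ and $2B\subseteq\Omega$, let $P$ be the polynomial of degree at most $k-2$ such that $D^j(u-P)$ has mean zero on $3B$ for $0\le j\le k-2$. Otherwise let $P=0$. Note that if $z\in2B\setminus\Omega$, then by convexity $u$ vanishes on half of the ball $B(z,r)\subseteq3B$. In all cases, repeated use of Poincar\'e's inequality gives
\begin{equation}\label{eq:Poincare}
\int_{3B}\abs{D^j(u-P)}\le Cr^{k-j}\theta\qquad\text{for }0\le j\le k-1 .
\end{equation}
Take $\eta\in C_c^\infty(2B)$ with $0\le\eta\le1$, $\eta=1$ on $B$ and $\abs{D^j\eta}\le Cr^{-j}$ for $j\le k$. Then $\varphi=\eta(u-P)$ belongs to $\U$ and satisfies (i). Write
\[
D^k\varphi=\eta D^ku+N,\qquad D^{k-1}\varphi=\eta D^{k-1}u+R .
\]
By the Leibniz rule and \eqref{eq:Poincare}, $\norm N_{L^1}+\norm{DR}_{L^1}\le C\theta$. By \eqref{eq:star},
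\[
F(x,\eta D^ku+N)+F(x,(1-\eta)D^ku-N)\le F(x,D^ku)+2L\abs N ,
\]
and integration gives (ii). Finally, \eqref{eq:dual} and \eqref{eq:Alvino} give $\int g\abs R\le\norm R_{p,1}\le C\norm{DR}_{L^1}$, which proves (iii).
\end{proof}

The next lemma is a perturbed form of Gehring's lemma, written for rearrangements. For this way of proving higher integrability see, for instance, \cite{FrMo}.

\begin{lemma}\label{lem:Gehring}
Let $1<q<\infty$, $\kappa\ge1$, $t_0>0$ and $\gamma>0$. Set $\beta=q^{-1}(4\kappa)^{-q}$ and let $0\le\varepsilon\le\beta^{1-1/q}/16$. Let $H:(0,\infty)\to(0,\infty)$ be continuous, with $t^{-1/p}H(t)$ nonincreasing, and assume that
\[
\Phi(t)=\Bigl(\int_0^tH(\tau)^q\frac{\dif\tau}\tau\Bigr)^{1/q}
\]
is bounded. If
\begin{equation}\label{eq:Gehring}
\Phi(t)\le\kappa H(t)+\varepsilon\Bigl(H(t_0)+\int_{t_0}^tH(\tau)\frac{\dif\tau}\tau\Bigr)+\gamma\qquad\text{for every }t\ge t_0,
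\end{equation}
then $H(t)\le4\gamma\,(t/t_0)^\beta$ for every $t\ge t_0$.
\end{lemma}

\begin{proof}
For $\tau\le t$ we have $H(\tau)\ge(\tau/t)^{1/p}H(t)$. Hence $\Phi^q\ge(p/q)H^q$, and so $H\le2\Phi$.

Since $\Phi$ is bounded, $t^{-\beta}\Phi(t)$ attains its maximum over $[t_0,\infty)$ at some point $t_*$. Thus
\begin{equation}\label{eq:max}
\Phi(t)\le(t/t_*)^\beta\,\Phi(t_*)\qquad\text{for every }t\ge t_0 .
\end{equation}
The right derivative of $t^{-q\beta}\Phi(t)^q$ at $t_*$ is nonpositive. This means that $H(t_*)^q\le q\beta\,\Phi(t_*)^q$, that is,
\[
\kappa H(t_*)\le\tfrac14\Phi(t_*).
\]

For integers $j\ge0$, let $I_j=[t_0,t_*]\cap(t_*e^{-(j+1)/\beta},t_*e^{-j/\beta}]$. If $I_j$ is not empty, then $t_*e^{-j/\beta}\ge t_0$, and H\"older's inequality and \eqref{eq:max} give
\[
\int_{I_j}H(\tau)\frac{\dif\tau}\tau\le\beta^{1/q-1}\Phi(t_*e^{-j/\beta})\le\beta^{1/q-1}e^{-j}\Phi(t_*).
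\]
We sum over $j$ and use $H(t_0)\le2\Phi(t_*)$ and $\beta\le1$ to get
\[
\varepsilon\Bigl(H(t_0)+\int_{t_0}^{t_*}H(\tau)\frac{\dif\tau}\tau\Bigr)\le4\varepsilon\beta^{1/q-1}\Phi(t_*)\le\tfrac14\Phi(t_*).
\]
Now \eqref{eq:Gehring} at $t=t_*$ yields $\Phi(t_*)\le2\gamma$. The conclusion follows from \eqref{eq:max}, $t_*\ge t_0$ and $H\le2\Phi$.
\end{proof}

\section{Proofs of the Main Results}

\subsection{From Lebesgue to Lorentz estimates}\label{sec:self}

\begin{proof}[Proof of Theorems~\ref{thm:first} and~\ref{thm:higher}]
Replacing $F$ by $SF$, and hence $L$ by $SL$, we may assume that
\begin{equation}\label{eq:hyp}
\norm{h_u}_{p,q}\le J(u)\qquad\text{for every }u\in\U .
\end{equation}
Fix an admissible weight $g$, and let $\Lambda\ge0$ be the least constant such that
\begin{equation}\label{eq:Lambda}
\int_{\R^n}gh_u\le\Lambda J(u)\qquad\text{for every }u\in\U .
\end{equation}
It is finite by \eqref{eq:hyp}, because $g$ is bounded and has bounded support. By \eqref{eq:dual}, it suffices to show that $\Lambda\le C(1+L)^{q-1}$ with $C$ independent of $g$. We may assume that $\Lambda\ge1$.

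Let $\delta>0$. By the minimality of $\Lambda$, there is $u\in\U$ such that, with $h=h_u$ and $m=\int gh$,
\begin{equation}\label{eq:almost}
0\le\Lambda J(u)<(1+\delta)m .
\end{equation}
In particular $m>0$.

\smallskip
\emph{Step 1. A reverse H\"older inequality.} For a ball $B$ of radius $r$, put $\theta(B)=r^{-1}\int_{3B}h$ and
\[
d(B)=\Bigl(\norm{h\chi_B}_{p,q}-C_1(1+L)\theta(B)-\frac1\Lambda\int_{2B}gh\Bigr)_+ .
\]
We claim that
\begin{equation}\label{eq:defect}
\sum_id(B_i)\le\delta m\qquad\text{whenever the balls }2B_i\text{ are pairwise disjoint.}
\end{equation}
We may assume that the family is finite and that $d(B_i)>0$ for all $i$. Let $\varphi_i$ be given by Lemma~\ref{lem:cut} for $u$ and $B_i$, and let $u'=u-\sum_i\varphi_i\in\U$. Since the $\varphi_i$ have disjoint supports,
\[
\sum_i\bigl(J(u)-J(u-\varphi_i)\bigr)=J(u)-J(u').
\]
Hence \eqref{eq:hyp} and properties (i) and (ii) give
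\[
\sum_i\norm{h\chi_{B_i}}_{p,q}\le\sum_iJ(\varphi_i)\le J(u)-J(u')+C_1L\sum_i\theta(B_i).
\]
On the other hand, $h_{u'}\ge h-\sum_ih_{\varphi_i}$. We apply \eqref{eq:Lambda} to $u'$ and use \eqref{eq:almost} and (iii):
\[
\Lambda\bigl(J(u)-J(u')\bigr)\le\delta m+\sum_i\int_{\R^n}gh_{\varphi_i}\le\delta m+\sum_i\Bigl(\int_{2B_i}gh+C_1\theta(B_i)\Bigr).
\]
As $\Lambda\ge1$, the last two inequalities imply \eqref{eq:defect}.

\smallskip
\emph{Step 2. Rearrangement.} Let $H(t)=t^{1/p}h^{**}(t)$, and define $\Phi$ as in Lemma~\ref{lem:Gehring}. The function $H$ is positive and continuous, and $t^{-1/p}H(t)$ is nonincreasing. Moreover $\Phi$ is bounded, because $H(t)\le\min\{t^{1/p}\norm h_{L^\infty},t^{-1/n}\norm h_{L^1}\}$.

Fix $t>0$, and put $\lambda=c_nh^{**}(t)$ and $U=\{\mathcal Mh>\lambda\}$. The set $U$ is open, and $\Leb(U)\le t$ by \eqref{eq:Herz}. Let $B_i$, of radius $r_i$, be the balls of Lemma~\ref{lem:Whitney}. Since $5B_i\not\subseteq U$, the mean of $h$ over $5B_i$ is at most $\lambda$, so $\theta(B_i)\le C\lambda r_i^{n-1}$. As $(n-1)p=n$,
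\[
\Bigl(\sum_i\theta(B_i)^p\Bigr)^{1/p}\le C\lambda\Bigl(\sum_ir_i^n\Bigr)^{1/p}\le C\lambda t^{1/p}\le CH(t).
\]
We use \eqref{eq:upper}, the triangle inequality in $\ell^p$ and the inclusion $\ell^1\subset\ell^p$. We then apply \eqref{eq:dual} and \eqref{eq:defect} to each of the $N_0$ disjoint families:
\begin{align*}
\norm{h\chi_U}_{p,q}
&\le C_1(1+L)\Bigl(\sum_i\theta(B_i)^p\Bigr)^{1/p}+\frac1\Lambda\sum_i\int_{2B_i}gh+\sum_id(B_i)\\
&\le C(1+L)H(t)+\frac{N_0}\Lambda\int_0^tg^*h^*+N_0\delta m .
\end{align*}
Since $h\le\lambda$ almost everywhere outside $U$, we have $h^*\le(h\chi_U)^*+\lambda$. By \eqref{eq:Hardy}, $\Phi(t)\le n\norm{h\chi_U}_{p,q}+C\lambda t^{1/p}$. Therefore
\begin{equation}\label{eq:oneD}
\Phi(t)\le C_2(1+L)H(t)+\frac{C_2}\Lambda\int_0^tg^*h^*+C_2\delta m\qquad\text{for every }t>0,
\end{equation}
where $C_2\ge1$ depends only on $n$, $q$ and $C_1$.

\smallskip
\emph{Step 3. Conclusion.} Choose $0<t_0<t_1$, depending only on $g$, such that $g\le t_0^{-1/n}$ and $\Leb(\{g>0\})\le t_1$. Since $g^*(\tau)\le\min\{t_0^{-1/n},\tau^{-1/n}\}$ and $h^*\le h^{**}$,
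\begin{equation}\label{eq:gh}
\int_0^tg^*h^*\le H(t_0)+\int_{t_0}^tH(\tau)\frac{\dif\tau}\tau\qquad\text{for }t\ge t_0 .
\end{equation}
Let $\kappa=C_2(1+L)$ and $\beta=q^{-1}(4\kappa)^{-q}$, and suppose that $\Lambda\ge16C_2\beta^{1/q-1}$. By \eqref{eq:oneD} and \eqref{eq:gh}, Lemma~\ref{lem:Gehring} applies with $\varepsilon=C_2/\Lambda$ and $\gamma=C_2\delta m$. Together with \eqref{eq:dual} and \eqref{eq:gh}, it gives
\[
m\le\int_0^{t_1}g^*h^*\le4C_2\,\delta m\,\Bigl(\frac{t_1}{t_0}\Bigr)^\beta\Bigl(1+\log\frac{t_1}{t_0}\Bigr).
\]
Here $m>0$, and $C_2$, $\beta$, $t_0$, $t_1$ do not depend on $\delta$. For small $\delta$ this is a contradiction. Hence $\Lambda<16C_2\beta^{1/q-1}=C(1+L)^{q-1}$.
\end{proof}

\subsection{Variable coefficients and optimality}\label{sec:cons}

\begin{theorem}\label{thm:variable}
Let $\Omega\subset\R^n$ be open, bounded and convex, let $E$ be a finite-dimensional space, and let $A(x,D)=\sum_{\abs\alpha\le k}A_\alpha(x)\partial^\alpha$ with $A_\alpha\in L^\infty(\Omega,\operatorname{Lin}(V,E))$. If
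\[
\norm{D^{k-1}u}_{L^p(\Omega)}\le C\norm{A(x,D)u}_{L^1(\Omega)}\qquad\text{for every }u\in C_c^\infty(\Omega,V),
\]
then the same estimate holds, with another constant, with $L^{p,1}(\Omega)$ in place of $L^p(\Omega)$.
\end{theorem}

For smooth coefficients, Hounie and Picon \cite{HP} proved that the hypothesis holds on small balls when the principal part, frozen at each point, is elliptic and canceling. Their local estimates thus hold with the optimal Lorentz target.

\begin{proof}[Proof of Theorem~\ref{thm:variable}]
Let $A_k(x,D)$ be the principal part of $A(x,D)$. For $u\in C_c^\infty(\Omega,V)$, the inequalities of Poincar\'e and H\"older give
\begin{equation}\label{eq:lower}
\sum_{j=0}^{k-1}\norm{D^ju}_{L^1}\le C\,\Leb(\supp u)^{1/n}\norm{D^{k-1}u}_{L^p}.
\end{equation}
If $B$ is a sufficiently small ball, the lower-order terms can therefore be absorbed, and $A_k(x,D)$ satisfies the $L^p$ estimate on $C_c^\infty(\Omega\cap B,V)$. By Theorem~\ref{thm:higher} it satisfies the $L^{p,1}$ estimate there. Let $(\zeta_i)$ be a finite smooth partition of unity on $\overline\Omega$ subordinate to such balls. By the Leibniz rule and \eqref{eq:lower},
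\[
\norm{D^{k-1}u}_{p,1}\le C\sum_i\norm{A_k(x,D)(\zeta_iu)}_{L^1}\le C\bigl(\norm{A(x,D)u}_{L^1}+\norm{D^{k-1}u}_{L^p}\bigr).
\]
The hypothesis bounds the last term.
\end{proof}

Our lower bounds come from cutting off critical singularities.

\begin{lemma}\label{lem:singular}
Let $w$ be a critical singularity. There are fields $u_R\in C_c^\infty(\R^n,V)$, for $R\ge2$, such that for every $q\in[1,\infty)$ and every continuous $F:\T_k\to\R$ that is positively homogeneous of degree one,
\[
\norm{D^{k-1}u_R}_{p,q}\ge c\,(\log R)^{1/q},\qquad
\int_{\R^n}F(D^ku_R)\le C\max_{\abs M=1}\abs{F(M)}+\log R\int_{\Sph}F(D^kw).
\]
The constants $c,C>0$ do not depend on $R$ or $F$.
\end{lemma}

\begin{proof}
Let $P_\rho$ be the Taylor polynomial of degree $k-2$ of $w$ at $(\rho,0,\dots,0)$, with $P_\rho=0$ if $k=1$. Integrating along paths in the connected annulus $\{\rho/2\le\abs x\le2\rho\}$, we find that $\abs{D^j(w-P_\rho)}\le C\rho^{k-n-j}$ there for $0\le j\le k$. Take $\eta\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$, and set
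\[
u_R(x)=\eta(x/R)\Bigl(P_1(x)-P_R(x)+\bigl(1-\eta(2x)\bigr)\bigl(w(x)-P_1(x)\bigr)\Bigr).
\]
On $Y=\{1<\abs x<R\}$ we have $D^{k-1}u_R=D^{k-1}w$. On $B(0,1)$ the field $D^ku_R$ does not depend on $R$, and $\abs{D^ku_R}\le CR^{-n}$ on $\{R\le\abs x\le2R\}$. Since $F(D^kw)$ is homogeneous of degree $-n$, the second inequality follows. The first one follows from H\"older's inequality in Lorentz spaces:
\[
\log R\int_{\Sph}\abs{D^{k-1}w}=\int_Y\frac{\abs{D^{k-1}u_R(x)}}{\abs x}\dif x\le C(\log R)^{1-1/q}\norm{D^{k-1}u_R}_{p,q}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:sharp}
Let $V=\R^n$ and, for $0\le\varepsilon\le1$, let $F_\varepsilon(M)=\abs{\tr M}+\abs{M-M^T}+\varepsilon\abs M$. Let $S_q(\varepsilon)$ be the best constant in $\norm u_{p,q}\le S\int F_\varepsilon(Du)$ on $C_c^\infty(\R^n,\R^n)$. Then $S_\infty(0)<\infty$ and $S_1(0)=\infty$. For $\varepsilon>0$ and $1\le q<\infty$,
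\[
S_q(\varepsilon)\le C\varepsilon^{-1/q}\qquad\text{and}\qquad S_1(\varepsilon)\ge c\,\varepsilon^{-1}.
\]
Hence Theorems~\ref{thm:first} and~\ref{thm:higher} fail for $q=\infty$, and the exponent $q-1$ cannot be lowered.
\end{proposition}

\begin{proof}
The identity $\Delta u_i=\partial_i\operatorname{div}u+\sum_j\partial_j(\partial_ju_i-\partial_iu_j)$ gives $\abs u\le C\abs x^{1-n}*F_0(Du)$. The weak-type estimate for the Riesz potential then shows that $S_\infty(0)<\infty$. By \eqref{eq:Alvino},
\[
\norm u_{p,q}^q\le\norm u_{p,\infty}^{q-1}\norm u_{p,1}\le\frac C\varepsilon\Bigl(\int_{\R^n}F_\varepsilon(Du)\Bigr)^q .
\]
The critical singularity $w(x)=x/\abs x^n$ satisfies $F_0(Dw)=0$. So Lemma~\ref{lem:singular} gives $c\log R\le S_1(\varepsilon)(1+\varepsilon\log R)$, and we let $R\to\infty$. The last assertion follows because $L$ can be chosen independently of $\varepsilon$.
\end{proof}

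\subsection{Estimates for elliptic and canceling integrands}\label{sec:char}

Throughout this section, $F:\T_k\to\R$ is continuous and positively homogeneous of degree one. We first extract a linear elliptic operator from $F$. This operator need not be canceling, even when $F$ is.

\begin{lemma}\label{lem:reduction}
Let $F$ be elliptic. There are an orthogonal projection $A$ of $\T_k$ onto a subspace $E$, a constant $c>0$, and a $1$--Lipschitz function $G:\T_k\to[0,\infty)$, positively homogeneous of degree one, such that
\begin{enumerate}
\item[(i)] for every $\xi\ne0$, the map $A(\xi):v\in V\mapsto A[v\otimes\xi^{\otimes k}]\in E$ is injective,
\item[(ii)] $c\abs{A[M]}\le G(M)$ for every $M\in\T_k$,
\item[(iii)] $\int G(D^ku)\le\int F(D^ku)$ for every $u\in C_c^\infty(\R^n,V)$,
\item[(iv)] if $F$ is canceling, then so is $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\Sigma=\{\sigma\in\T_k:\sigma\cdot M\le F(M)\text{ for all }M\}$ is convex, and it is not empty by ellipticity. Let $E$ be the span of $\Sigma-\Sigma$. Then (i) restates the ellipticity of $F$.

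Take $\sigma_0$ in the relative interior of $\Sigma$, and put $\widetilde F(M)=F(M)-\sigma_0\cdot M$. There is $c\in(0,1]$ such that $\sigma_0+e\in\Sigma$ for all $e\in E$ with $\abs e\le c$. Thus $\widetilde F(M)\ge c\abs{A[M]}$. Define
\[
G(M)=\inf_{N\in\T_k}\bigl(\widetilde F(N)+\abs{M-N}\bigr).
\]
This function is $1$--Lipschitz and positively homogeneous, and $c\abs{A[M]}\le G(M)\le\widetilde F(M)$. This gives (ii), and also (iii) because $\int D^ku=0$.

Let $w$ be a critical singularity. By the divergence theorem and the homogeneity of $D^{k-1}w$, the integral of $D^kw$ over $\{1<\abs x<2\}$ vanishes. Hence $\int_{\Sph}D^kw=0$. If $F$ is canceling, it follows that $\widetilde F(D^kw)$ is positive at some point of $\Sph$. Since $\widetilde F$ is continuous and nonnegative, $G$ has the same zeros as $\widetilde F$, and (iv) follows.
\end{proof}

We recall the usual representation formulas for the elliptic operator $A$; see \cite{Stein} for the facts on homogeneous multipliers. Let $A(\xi)^\dagger=(A(\xi)^*A(\xi))^{-1}A(\xi)^*$, and define the kernel $K$ by
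\[
\widehat K(\xi)e=\frac1{2\pi i}\,\bigl(A(\xi)^\dagger e\bigr)\otimes\xi^{\otimes(k-1)},\qquad e\in E .
\]
This multiplier is odd, purely imaginary, smooth outside the origin and homogeneous of degree $-1$. So $K$ is real, smooth outside the origin and homogeneous of degree $1-n$. For $u\in C_c^\infty(\R^n,V)$ and $f=A[D^ku]$,
\begin{equation}\label{eq:repr}
D^{k-1}u=K*f,\qquad D^ku=Tf,
\end{equation}
where $T$ has the symbol $e\mapsto(A(\xi)^\dagger e)\otimes\xi^{\otimes k}$. The operator $T$ is of weak type $(1,1)$, and outside the support of its argument it is given by convolution with $DK$.

For $e\in E$, the distributional derivative of $Ke$ is a symmetric tensor, as its Fourier transform shows. By Poincar\'e's lemma, $Ke=D^{k-1}w_e$ for a distribution $w_e$ on $\R^n$, which is smooth outside the origin. If $Ke=0$, then $e$ is orthogonal to all the vectors $A(\xi)v$. These span $E$, because the tensors $v\otimes\xi^{\otimes k}$ span $\T_k$. Therefore
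\begin{equation}\label{eq:we}
w_e\text{ is a critical singularity for every }e\in E\setminus\{0\}.
\end{equation}

In view of Theorem~\ref{thm:higher}, an estimate with any finite second exponent is enough. The proof below passes through an estimate of Hardy type and an estimate in $\dot H^{-n/2}$, whose linear counterparts are found in \cite{BVS} and \cite{Mazya}.

\begin{lemma}\label{lem:nonoptimal}
If $F$ is elliptic and canceling, then $\norm{D^{k-1}u}_{p,2n}\le C\int G(D^ku)$ for every $u\in C_c^\infty(\R^n,V)$.
\end{lemma}

\begin{proof}
Put $f=A[D^ku]$ and $I=\int G(D^ku)$, so that $\norm f_{L^1}\le CI$. Fix a radial function $\phi\in C_c^\infty(B(0,1/2))$ with $0\le\phi\le1$ and $\phi=1$ on $B(0,1/4)$. For $a\in\R^n$ and $r>0$, set
\[
e(a,r)=\int_{\R^n}\phi\Bigl(\frac{y-a}r\Bigr)f(y)\dif y\in E .
\]

\emph{Step 1.} We claim that
\begin{equation}\label{eq:mass}
\abs{e(a,r)}\le C\int_{r<\abs{x-a}<2r}G(D^ku)\dif x+C\int_{\R^n}\min\Bigl\{\frac{\abs{y-a}}r,\frac r{\abs{y-a}}\Bigr\}\abs{f(y)}\dif y .
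\end{equation}
Replacing $u$ by $r^{n-k}u(a+r\,\cdot)$, we may take $a=0$ and $r=1$. Write $e=e(0,1)$ and $Y=\{1<\abs x<2\}$, and let $\omega$ be the last integral in \eqref{eq:mass}. We may assume that $e\ne0$.

By \eqref{eq:we}, Lemma~\ref{lem:reduction}(iv) and compactness, $\int_YG(DK(x)e')\dif x$ has a positive lower bound over unit vectors $e'\in E$. The integrand is uniformly bounded. Hence there is $\gamma>0$, depending only on $A$ and $G$, such that
\begin{equation}\label{eq:big}
\Leb\bigl(\{x\in Y:G(DK(x)e)\ge2\gamma\abs e\}\bigr)\ge2\gamma .
\end{equation}
Split $f=f_1+f_2+f_3$, with $f_1=\phi f$ and $f_3=f\chi_{\{\abs y\ge4\}}$. For $x\in Y$,
\[
\abs{Tf_1(x)-DK(x)e}\le C\int\abs y\abs{f_1(y)}\dif y\le C\omega,\qquad
\abs{Tf_3(x)}\le C\int\frac{\abs{f_3(y)}}{\abs y^n}\dif y\le C\omega .
\]
Moreover $\norm{f_2}_{L^1}\le4\omega$. By \eqref{eq:repr} and the weak type $(1,1)$ of $T$,
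\begin{equation}\label{eq:small}
\Leb\bigl(\{x\in Y:\abs{D^ku(x)-DK(x)e}>\gamma\abs e\}\bigr)\le\frac{C\omega}{\gamma\abs e}.
\end{equation}
If the right-hand side of \eqref{eq:small} exceeds $\gamma$, then $\abs e\le C\gamma^{-2}\omega$. Otherwise, since $G$ is $1$--Lipschitz, \eqref{eq:big} and \eqref{eq:small} show that $G(D^ku)\ge\gamma\abs e$ on a subset of $Y$ of measure at least $\gamma$. Then $\abs e\le\gamma^{-2}\int_YG(D^ku)$. This proves \eqref{eq:mass}.

\smallskip
\emph{Step 2.} Integrating \eqref{eq:mass} against $\mathrm dr/r$, we get $\int_0^\infty\abs{e(a,r)}\dif r/r\le CI$ for every $a\in\R^n$. Since $\phi$ is radial and $\phi(0)=1$,
\[
\int_0^\infty r^n\widehat\phi(r\xi)\frac{\dif r}r=\frac1{\mathcal H^{n-1}(\Sph)\,\abs\xi^n}.
\]
The theorems of Plancherel and Fubini now give
\begin{equation}\label{eq:Hn2}
\int_{\R^n}\frac{\abs{\widehat f(\xi)}^2}{\abs\xi^n}\dif\xi
=\mathcal H^{n-1}(\Sph)\int_0^\infty\!\!\int_{\R^n}f(a)\cdot e(a,r)\dif a\,\frac{\dif r}r\le CI^2 .
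\end{equation}
The integrals on the Fourier side converge absolutely because $\widehat f$ is a Schwartz function and $\widehat f(0)=0$.

\smallskip
\emph{Step 3.} Let $(W_j)_{j\in\mathbb Z}$ be the Littlewood--Paley pieces of $D^{k-1}u=K*f$. By the homogeneity of $\widehat K$ and by \eqref{eq:Hn2},
\[
\sup_j2^j\norm{W_j}_{L^1}\le CI,\qquad\sum_j2^{j(2-n)}\norm{W_j}_{L^2}^2\le CI^2 .
\]
With $s=2n/(2n-1)$, H\"older's inequality gives
\[
2^{j/2}\norm{W_j}_{L^s}\le\bigl(2^j\norm{W_j}_{L^1}\bigr)^{1-1/n}\bigl(2^{j(1-n/2)}\norm{W_j}_{L^2}\bigr)^{1/n}.
\]
Thus $\sum_j(2^{j/2}\norm{W_j}_{L^s})^{2n}\le CI^{2n}$, that is, $\norm{D^{k-1}u}_{\dot B^{1/2}_{s,2n}}\le CI$. Since $n/s-n/p=1/2$, we conclude by Peetre's embedding $\dot B^{n/s-n/p}_{s,q}(\R^n)\subset L^{p,q}(\R^n)$, valid for $1\le s<p$ and $1\le q\le\infty$ \cite{Peetre}.
\end{proof}

We turn to the necessity of ellipticity. A function on $\T_k$ is \emph{rank-one convex} if it is convex on every line parallel to a tensor $v\otimes\xi^{\otimes k}$. We use two known results.
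\begin{enumerate}
\item[(a)] If the quasiconvex envelope
\[
QF(M)=\inf\Bigl\{\int_{(0,1)^n}F(M+D^k\psi):\psi\in C_c^\infty((0,1)^n,V)\Bigr\}
\]
is finite everywhere, then it is rank-one convex, and hence locally Lipschitz. See \cite[Proposition 3.4]{FoMu}, where the same envelope is defined with periodic test fields, and \cite{KK}.
\item[(b)] (Kirchheim and Kristensen \cite[Theorem 1.1]{KK}.) If $\Psi:\T_k\to\R$ is rank-one convex and positively homogeneous of degree one, then for each $M=v\otimes\xi^{\otimes k}$ there is a linear form $\ell\le\Psi$ with $\ell(M)=\Psi(M)$.
\end{enumerate}

\begin{lemma}\label{lem:necessity}
If \eqref{eq:char} holds with $q=\infty$, then $F$ is elliptic.
\end{lemma}

\begin{proof}
Given $M\in\T_k$, choose $u\in C_c^\infty(\R^n,V)$ with $D^ku=M$ on $(0,1)^n$. The inequality $\int F(D^k(u+\psi))\ge0$ shows that $QF(M)>-\infty$; with $u=0$ it shows that $QF(0)=0$. The function $QF\le F$ is positively homogeneous. By (a) it is therefore rank-one convex and Lipschitz.

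We check that \eqref{eq:char} with $q=\infty$ also holds for $QF$. Fix $u$ and $\varepsilon>0$, and consider the cubes $Z=z+(0,\rho)^n$, with $z\in\rho\mathbb Z^n$, that meet the support of $u$. On each of them, add to $u$ the field $\rho^k\psi_Z((x-z)/\rho)$, where $\psi_Z$ realizes $QF(D^ku(z))$ up to $\varepsilon$. Since $F$ and $QF$ are continuous and $D^ku$ has compact range, the $\psi_Z$ can be taken from a finite set that does not depend on $\rho$. As $\rho\to0$, the resulting fields $u_\rho$ satisfy $D^{k-1}u_\rho\to D^{k-1}u$ uniformly, and
\[
\limsup_{\rho\to0}\int_{\R^n}F(D^ku_\rho)\le\int_{\R^n}QF(D^ku)+\varepsilon\,\Leb(\supp u).
\]
The claim follows from the lower semicontinuity of $\norm\cdot_{p,\infty}$, on letting $\varepsilon\to0$.

Now let $M=v\otimes\xi^{\otimes k}$ with $v\ne0$ and $\abs\xi=1$. Choose orthonormal coordinates $x=(x',x_n)$ with $x_n=\xi\cdot x$. Take nonzero functions $\zeta\in C_c^\infty(\R^{n-1})$ and $\psi\in C_c^\infty(\R)$ with $\zeta\ge0$, and put $u_R(x)=\zeta(x'/R)\psi(x_n)v$. As $R\to\infty$,
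\[
D^ju_R(x)=\zeta(x'/R)\,\psi^{(j)}(x_n)\,v\otimes\xi^{\otimes j}+O(1/R)\qquad\text{for }j\le k,
\]
and the support of $u_R$ has measure $O(R^{n-1})$. The positive and negative parts of $\psi^{(k)}$ have the same integral. Since $QF$ is Lipschitz, there are $c,c'>0$ such that for large $R$
\[
c\,R^{(n-1)/p}\le\int_{\R^n}QF(D^ku_R)=c'R^{n-1}\bigl(QF(M)+QF(-M)\bigr)+O(R^{n-2}).
\]
As $(n-1)/p=n-2+1/n$, we must have $QF(M)+QF(-M)>0$. By (b), there are linear forms $\ell_1,\ell_2\le QF\le F$ with $\ell_1(M)=QF(M)$ and $\ell_2(-M)=QF(-M)$. They satisfy $\ell_1(M)>\ell_2(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
If $F$ is elliptic, then \eqref{eq:repr} and Lemma~\ref{lem:reduction} give $\abs{D^{k-1}u}\le C\abs x^{1-n}*G(D^ku)$, and \eqref{eq:char} follows for $q=\infty$. If $F$ is also canceling, Lemma~\ref{lem:nonoptimal} allows us to apply Theorem~\ref{thm:higher} to $G$, with $\Omega=\R^n$ and $q=2n$. By Lemma~\ref{lem:reduction}(iii) we obtain \eqref{eq:char} for $q=1$, and hence for every $q$.

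Conversely, \eqref{eq:char} for any $q$ implies the case $q=\infty$, so $F$ is elliptic by Lemma~\ref{lem:necessity}. If $q<\infty$, Lemma~\ref{lem:singular} rules out a critical singularity with $\int_{\Sph}F(D^kw)\le0$, so $F$ is canceling.
\end{proof}

\begin{proof}[Proof of \eqref{eq:ex1} and \eqref{eq:ex2}]
In complex notation, the square of the integrand $F(Du)$ of \eqref{eq:ex1} is
\[
2\abs{\bar\partial u}^2+2\min\bigl\{(\operatorname{Re}\partial u)^2,(\operatorname{Im}\partial u)^2\bigr\}.
\]
Thus $F(Du)\ge\abs{\bar\partial u}$, and $F$ is elliptic. A critical singularity with $F(Dw)=0$ is holomorphic, so $w(z)=c/z$ with $c\ne0$. But $-c/z^2$ takes values outside $\R\cup i\R$. Hence $F$ is canceling.

The integrand $F(D^2u)$ of \eqref{eq:ex2} dominates $\abs{\Delta u}$, so it is elliptic. A critical singularity with $F(D^2w)=0$ is harmonic, so $w(x)=c\abs x^{2-n}+c'$ with $c\ne0$. The Hessian of this function is invertible. Hence $F$ is canceling, and Theorem~\ref{thm:char} gives both inequalities.

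In each case, the convex envelope of $F$ vanishes on the linear span of the zeros of $F$. This span consists of the conformal matrices in the first case and of the trace-free symmetric matrices in the second. The singularities $1/z$ and $\abs x^{2-n}$ show that these envelopes are not canceling, as asserted in the introduction.
\end{proof}

\end{document}
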